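# Pairs of quadrics in eight variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hardy–Littlewood asymptotic formula, with a power saving, for every nonsingular pair of integral quadratic forms in $s\ge 8$ variables. It was previously known for $s\ge 9$, which is the limit of arguments based on square-root cancellation. We also improve the error term for every $s\ge 9$. All results are unconditional.

## 1. Introduction

Let $F=(F_1,F_2)$ be a pair of integral quadratic forms in $s$ variables. We assume that $F$ is *nonsingular*: the gradients $\nabla F_1,\nabla F_2$ are linearly independent at every nonzero complex solution of $F(x)=0$. For $w\in C_c^\infty(\mathbb R^s)$ put
$$N_w(P)=\sum_{x\in\mathbb Z^s,\ F(x)=0}w(x/P).$$
Write $e(t)=e^{2\pi it}$, and define
$$S_q(a,u)=\sum_{x\bmod q}e\Big(\frac{a\cdot F(x)+u\cdot x}{q}\Big),\qquad I(\gamma,z)=\int_{\mathbb R^s}w(x)\,e(\gamma\cdot F(x)-z\cdot x)\,dx.$$
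The singular series and singular integral are
$$\mathfrak S=\sum_{q\ge1}q^{-s}\sum_{\substack{a\bmod q\\ \gcd(a_1,a_2,q)=1}}S_q(a,0),\qquad \mathfrak J(w)=\int_{\mathbb R^2}I(\gamma,0)\,d\gamma .$$
The problem is to prove, for some $\Delta>0$, that
$$N_w(P)=\mathfrak S\,\mathfrak J(w)\,P^{s-4}+O(P^{s-4-\Delta}).\tag{1}$$

### Previous results

Birch [1] obtained an asymptotic formula for $s\ge14$, and Munshi [13] for $s\ge11$. Heath-Brown and Pierce [8] treated certain split pairs with $s\ge10$. Cook [5] treated diagonal pairs with $s\ge9$, and Vishe [16] reached $s\ge9$ over $\mathbb F_q(t)$. The two strongest results over $\mathbb Q$ are the following.

* **Li, Rydin Myerson and Vishe** [11] proved (1) with any $\Delta<1/6$ for even $s\ge10$, and any $\Delta<1/15$ for odd $s\ge11$. They obtained $s=9$ under the generalized Lindelöf hypothesis (GLH). Their minor arc estimate [11, Lemma 5.3] saves $P^{(s-8)/3-c-\varepsilon}$. Here $c=1/2$ for even $s$, $c=14/15$ for odd $s$, and $c=4/15$ for odd $s$ under GLH.
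* **Kim and Yeon** [10] proved the asymptotic formula, with an unspecified power saving, for smooth intersections of $R$ quadrics in at least $4R+1$ variables. This gives (1) unconditionally for $s\ge9$.

For $s=8$, Heath-Brown [7] proved the Hasse principle. Asymptotic formulae in eight variables are known for some special singular pairs [3], but to our knowledge the nonsingular case was open.

### New results

**Theorem 1.** *Let $F$ be a nonsingular pair in $s\ge8$ variables, and let $w\in C_c^\infty(\mathbb R^s)$. Then $\mathfrak S$ and $\mathfrak J(w)$ converge absolutely, and (1) holds with*
$$\Delta=\frac{s-8}{3}+\frac1{10^5s^3}.$$

The main point is the case $s=8$. There the main term has order $P^{s/2}$, so even square-root cancellation at every point of the minor arcs would not suffice. For $s\ge9$, the exponent exceeds all of those in [11], including the conditional ones.

**Corollary 2.** *Let $F$ be a nonsingular pair in $s\ge8$ variables. There is $\delta>0$ such that*
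$$\#\{x\in\mathbb Z^s\cap[-P,P]^s:F(x)=0\}=c_FP^{s-4}+O(P^{s-4-\delta}),$$
*where $c_F$ is the product of $\mathfrak S$ and the real density of the cube $[-1,1]^s$.*

After Möbius inversion, the case $s=8$ is the Manin–Peyre asymptotic for smooth intersections of two quadrics in $\mathbb P^7_{\mathbb Q}$.

### Method

We have $N_w(P)=\int_{[0,1]^2}S(\alpha)\,d\alpha$, where
$$S(\alpha)=\sum_{x\in\mathbb Z^s}w(x/P)\,e(\alpha\cdot F(x)).$$
For $s=8$ the proof has two parts.

First (§§3–5), we show that $P^{-4}S$ has norm $O(P^\varepsilon)$ in $L^{1+\tau}$ of the minor arcs, for a fixed $\tau>0$. As in [10], we bound $S$ by a lattice height. A relative of the moment estimate of [10] gives only $\tau=0$. To go further, we count fractions in the étale algebra of the pencil that lie near a fixed plane. For this we adapt the determinant method of Bombieri and Pila [2], in an approximate form (compare [6]).

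Second (§6), this extra integrability lets us use an approximate partition of unity, as in Jutila's circle method [9]. We may then take the moduli to be products of two primes, a device used by Munshi [12], and this produces the required cancellation. The size of the moduli, the lattices $\mathbb Za+q\mathbb Z^2$, and the averaging over multiples of $a$ come from [11] and [16].

### Quoted results and conventions

Besides textbook facts, such as Poisson summation and Minkowski's theorems, we use two results. Write $F_i(x)=\frac12x^TM_ix$ with $M_i$ integral and symmetric, and put
$$M_\alpha=\alpha_1M_1+\alpha_2M_2,\qquad f(\alpha)=\det M_\alpha .$$

**(R)** (Reid [14, Proposition 2.1].) If $F$ is nonsingular, then $f$ is a nonzero binary form with no repeated factor.

**(C)** (Cohen [4]; see [15, Chapter 13].) Let $g\in\mathbb Z[t,u_1,\dots,u_n]$ be irreducible over $\mathbb Q$, of degree at least $2$ in $t$. For $U\ge2$, the number of $u\in\mathbb Z^n\cap[-U,U]^n$ for which $g(t,u)$ has a rational root is $O_g(U^{n-1/2}\log U)$.

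Throughout, $s\ge8$, $P$ is large, and $|\cdot|$ is the maximum norm. The small number $\varepsilon>0$ may change from line to line. Implied constants may depend on $F$, $w$ and $\varepsilon$. Replacing $F$ by a $\mathrm{GL}_2(\mathbb Z)$-equivalent pair, we assume $\det M_1\ne0$.

## 2. The major arcs

**Lemma 3.** *Let $A_1,A_2$ be fixed integral $n\times n$ matrices, $n\ge2$, and put $A_a=a_1A_1+a_2A_2$. Suppose that $\det A_a$ is a nonzero binary form with no repeated factor. Then $A_a$ has rank at least $n-1$ for all nonzero $a\in\mathbb C^2$. If $a\in\mathbb Z^2$ and $\gcd(a,q)=1$, the kernel of $A_a$ on $(\mathbb Z/q\mathbb Z)^n$ has $O(q)$ elements.*

*Proof.* A point where the rank is at most $n-2$ is a multiple zero of the determinant. This proves the first claim.

By the Nullstellensatz, the ideal of $\mathbb Z[a_1,a_2]$ generated by the minors of order $n-1$ contains $ma_1^k$ and $ma_2^k$, for some fixed positive integers $m,k$. We may assume $a\neq0$. If $d_1\mid\dots\mid d_n$ are the elementary divisors of $A_a$, it follows that $d_1\cdots d_{n-1}$ divides $m\gcd(a_1,a_2)^k$. So the kernel has $\prod_i\gcd(d_i,q)\le mq$ elements. ∎

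Poisson summation gives
$$S\Big(\frac aq+\frac\gamma{P^2}\Big)=\Big(\frac Pq\Big)^s\sum_{u\in\mathbb Z^s}S_q(a,u)\,I\Big(\gamma,\frac{Pu}q\Big).\tag{2}$$
Put
$$W=P^{3/5}\quad(s=8),\qquad W=P^{4/5}\quad(s\ge9).$$
Let $\mathfrak M\subset(\mathbb R/\mathbb Z)^2$ consist of the points $a/q+\gamma/P^2$ with $\gcd(a,q)=1$ and $q(1+|\gamma|)\le W$. The arcs about distinct fractions are disjoint, since $2W^2<P^2$. Let $\mathfrak m$ be the complement of $\mathfrak M$.

**Lemma 4.** *Both $\mathfrak S$ and $\mathfrak J(w)$ converge absolutely, and*
$$\int_{\mathfrak M}S(\alpha)\,d\alpha=P^{s-4}\big(\mathfrak S\,\mathfrak J(w)+O(W^{-(s-7)/2})\big).$$

*Proof.* Integration by parts gives $I(\gamma,z)\ll_N((1+|\gamma|)/|z|)^N$. So on $\mathfrak M$ the terms $u\ne0$ in (2) contribute $O_N(P^{-N})$ for every $N$.

Squaring and using Lemma 3, we find $|S_q(a,0)|^2\le q^s\,\#\ker(M_a\bmod q)\ll q^{s+1}$. By Lemma 3 and compactness, $M_\gamma$ has at least $s-1$ eigenvalues of absolute value $\gg|\gamma|$. Hence
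$$|I(\gamma,0)|^2\ll\int_{|h|\ll1}(1+|M_\gamma h|)^{-s}\,dh\ll(1+|\gamma|)^{1-s}.$$
Together these give
$$q^{-s}S_q(a,0)I(\gamma,0)\ll\big(q(1+|\gamma|)\big)^{-(s-1)/2}.$$
The triples $(q,a,\gamma)$ with $q(1+|\gamma|)\le X$ have total measure $\ll\sum_{q\le X}q^2(X/q)^2\le X^3$. Summing over dyadic $X$ proves the lemma. ∎

This error term is acceptable for Theorem 1. It saves $P^{3/10}$ when $s=8$. When $s\ge9$ the exponent saved is $\frac{2(s-7)}5=\frac{s-8}3+\frac{s-2}{15}$. It remains to bound $\int_{\mathfrak m}S$.

## 3. Heights attached to the pencil

Let $D=\det M_1$ and $\theta=DM_1^{-1}M_2$. By (R), the integral matrix $\theta$ has distinct eigenvalues. So
$$K=\mathbb Q[\theta]=\prod_jK_j$$
is a product of number fields, of degrees $s_j$ with $\sum s_j=s$. Also $\mathbb Q^s$ is a free $K$-module of rank one. Let $\mathcal O_j$ be the ring of integers of $K_j$, and put $\mathcal O=\prod_j\mathcal O_j$.

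Let $\Sigma=\bigsqcup_j\Sigma_j$ be the set of the $s$ homomorphisms $K\to\mathbb C$, where $\Sigma_j$ consists of those that factor through $K_j$. We write them as $x\mapsto x_v$. On $K\otimes\mathbb R$, and likewise on each factor, put $|x|=\max_v|x_v|$. We often use the norm inequality
$$\prod_{v\in\Sigma_j}|c_v|\ge1\qquad(0\ne c\in\mathcal O_j).\tag{3}$$

For $\alpha\in\mathbb R^2$ put
$$\xi(\alpha)=D\alpha_1+\theta\alpha_2=DM_1^{-1}M_\alpha\in K\otimes\mathbb R .$$
We use the same symbol for its projections to the factors. The $s$ linear forms $\xi_v(\alpha)=D\alpha_1+\theta_v\alpha_2$ are pairwise non-proportional, and $\xi(\mathbb Z^2)\subset\mathcal O$. Fix $A\ge2$ such that $|\xi(\alpha)|\le A|\alpha|$ for all $\alpha$.

For $T\ge1$ consider the lattice
$$\Lambda_j(\alpha,T)=\big\{\big(c/T,\ T(c\,\xi(\alpha)-d)\big):c,d\in\mathcal O_j\big\}\subset(K_j\otimes\mathbb R)^2.$$
Its covolume is independent of $\alpha$ and $T$. If $\lambda$ is the length of a shortest nonzero vector, define the *height*
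$$y_j(\alpha,T)=\max(1,1/\lambda).$$
This is $\mathbb Z^2$-periodic in $\alpha$, and $1\le y_j\le T$ by (3).

For any family of numbers $(Y_j)$, we write $Y_{(1)}\ge\dots\ge Y_{(s)}$ for the list in which each $Y_j$ is repeated $s_j$ times.

Suppose that $(c,d)$ and $(c',d')$ give vectors of $\Lambda_j$ of lengths $l$ and $l'$. Since $cd'-c'd=c'(c\xi-d)-c(c'\xi-d')$, inequality (3) shows that
$$2ll'<1\quad\Longrightarrow\quad cd'=c'd.\tag{4}$$

**Lemma 5.** *We have $S(\alpha)\ll P^{s/2}\prod_{i=1}^s y_{(i)}(\alpha,P)^{1/2}$.*

*Proof.* Weyl differencing and Poisson summation give
$$|S(\alpha)|^2\ll P^s\sum_{h,m\in\mathbb Z^s}\big(1+|h|/P+P|M_\alpha h-m|\big)^{-2s-1}.$$
Fix a $K$-linear isomorphism $\iota:\mathbb Q^s\to K$ with $\iota(\mathbb Z^s)\subset\mathcal O$. Put $c=\iota(h)$ and $d=\iota(DM_1^{-1}m)$. Then $c\,\xi(\alpha)-d=\iota(DM_1^{-1}(M_\alpha h-m))$. So, with $\Lambda=\prod_j\Lambda_j(\alpha,P)$,
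$$|S(\alpha)|^2\ll P^s\sum_{z\in\Lambda}(1+|z|)^{-2s-1}\ll P^s\,\#\{z\in\Lambda:|z|\le\tfrac12\}.$$
For the last step, cover the space by balls of radius $1/4$ and take differences within each ball.

By (4), the vectors of $\Lambda_j$ of length at most $1/2$ come from a single $K_j$-line. They therefore lie in a real subspace of dimension $s_j$. They are $1/y_j$-separated, so there are $O(y_j^{s_j})$ of them. ∎

**Lemma 6.** *Let $\alpha\in\mathfrak m$. Then $y_{(8)}(\alpha,P)\le P^{1/2}$. If $s\ge9$, then $y_{(8)}(\alpha,P)\le3AP^{1/3}$.*

*Proof.* Suppose that $y_{(8)}\ge Y\ge3AP^{1/3}$. Let $J=\{j:y_j\ge Y\}$, and put $n=\sum_{j\in J}s_j\ge8$ and $\mathcal O_J=\prod_{j\in J}\mathcal O_j$.

By Dirichlet's theorem, $\alpha=a/q+\gamma/P^2$ with $\gcd(a,q)=1$, $q\le P^{4/3}$ and $|q\alpha-a|\le P^{-2/3}$. In each $\Lambda_j$, the pair $(q,\xi(a))$ gives a vector of length at most $AP^{1/3}$.

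Choose $c,d\in\mathcal O_J$ whose components give shortest vectors of the $\Lambda_j$. By (4), $qd=c\,\xi(a)$. In particular, no component of $c$ vanishes. Also $c\,\xi(\alpha)-d=c\,\xi(\gamma)/P^2$, so
$$|c_v|(1+|\xi_v(\gamma)|)\le2P/Y\qquad(v\in\Sigma_j,\ j\in J).$$

The ideal $c\mathcal O_J$ lies in $\{z\in\mathcal O_J:z\,\xi(a)\in q\mathcal O_J\}$. This subgroup has index $\gg q^{n-1}$, by Lemma 3 applied to multiplication by $\xi(a)$. Hence $\prod_v|c_v|\gg q^{n-1}$. Moreover $|\xi_v(\gamma)|\gg|\gamma|$ for all but at most one $v$. Multiplying over $v$, and using $Y\le P$, we obtain
$$q(1+|\gamma|)\ll(P/Y)^{n/(n-1)}\le(P/Y)^{8/7}.$$
Take $Y=P^{1/2}$, or $Y=3AP^{1/3}$ when $s\ge9$. Since $4/7<3/5$ and $16/21<4/5$, we get $\alpha\in\mathfrak M$, a contradiction. ∎

Next we estimate the measure of the sets
$$\mathcal H(T;(Y_j))=\{\alpha\in[0,1]^2:y_j(\alpha,T)\ge Y_j\text{ for all }j\}\qquad(Y_j\ge1).$$
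If $y_j\ge Y_j>1$, a shortest vector gives $c,d\in\mathcal O_j$ with $|c|\le T/Y_j$ and $|c\,\xi(\alpha)-d|\le1/(TY_j)$. By (3), $c\ne0$ and $|c_v|\ge T^{-s}$ for all $v\in\Sigma_j$.

Dyadic subdivision therefore covers $\mathcal H$ by $O((\log2T)^s)$ *cells*. A cell is specified by positive numbers $C_v\le T/Y_j$, for $v\in\Sigma_j$ and $Y_j>1$. It consists of those $\alpha\in[0,1]^2$ such that, for every $j$ with $Y_j>1$, there are $c,d\in\mathcal O_j$ satisfying
$$\frac{C_v}2<|c_v|\le C_v,\qquad\Big|\xi_v(\alpha)-\frac{d_v}{c_v}\Big|\le\delta_v:=\frac2{TY_jC_v}\qquad(v\in\Sigma_j).\tag{5}$$

**Lemma 7.** *For each nonempty cell $E$ there are numbers $\rho_v\in(0,1]$, $v\in\Sigma$, such that*
$$\prod_{v\in\Sigma_j}\rho_v\ll\prod_{v\in\Sigma_j}\frac{C_v}{TY_j}\quad\text{whenever }Y_j>1,$$
*and $\operatorname{meas}E\ll\rho_v\rho_{v'}$ for all distinct $v,v'\in\Sigma$.*

*Proof.* If $Y_j=1$, or if $\prod_{v\in\Sigma_j}AC_v^2\delta_v\ge1/2$, put $L_j=1$ and $\rho_v=1$ for $v\in\Sigma_j$. Otherwise define $L_j>0$ and $\rho_v$ by
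$$\prod_{v\in\Sigma_j}AC_v^2(L_j+\delta_v)=\frac12,\qquad\rho_v=\frac{\delta_v}{L_j+\delta_v}.$$
Then $L_j\le1$, since $\prod_{v\in\Sigma_j} C_v\ge1$ by (3). The first assertion holds in either case, because $C_v^2\delta_v=2C_v/(TY_j)$.

Fix pairwise independent real linear forms $\ell_v$ on $\mathbb R^2$ with $|\ell_v(\beta)|\ll|\xi_v(\beta)|$. When $\theta_v$ is real, take $\ell_v=\xi_v$. Otherwise $|\xi_v(\beta)|\asymp|\beta|$, so $\ell_v$ may be chosen freely. We claim that
$$\alpha,\alpha'\in E,\quad|\alpha-\alpha'|\le L_j\quad\Longrightarrow\quad|\ell_v(\alpha-\alpha')|\ll\rho_vL_j\qquad(v\in\Sigma_j).\tag{6}$$

This is trivial in the first case above. In the second, let $(c,d)$ and $(c',d')$ correspond to $\alpha$ and $\alpha'$ in (5). Then $|c_vd'_v-c'_vd_v|\le AC_v^2(L_j+\delta_v)$, so $d/c=d'/c'$ by (3). Thus $|\xi_v(\alpha-\alpha')|\ll\min(\delta_v,L_j)\le2\rho_vL_j$, proving (6).

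Now let $v\in\Sigma_j$ and $v'\in\Sigma_{j'}$ be distinct, with $L_j\ge L_{j'}$. Consider the part of $E$ in a square of side $L_j$. By (6), the values of $\ell_v$ on this set lie in an interval of length $O(\rho_vL_j)$.

Each line $\ell_v=\text{const}$ meets the square in $O(L_j/L_{j'})$ segments of length at most $L_{j'}$. By (6) for $v'$, the set $E$ meets each segment in a set of length $O(\rho_{v'}L_{j'})$. By Fubini's theorem, the part of $E$ in the square has measure $O(\rho_v\rho_{v'}L_j^2)$. Summing over $O(L_j^{-2})$ squares completes the proof. ∎

**Proposition 8.** *We have $\operatorname{meas}\mathcal H(T;(Y_j))\ll T^\varepsilon\,(Y_{(1)}Y_{(2)})^{-2}$.*

*Proof.* For every nonempty cell and every $j$ we have $\prod_{v\in\Sigma_j}\rho_v\ll Y_j^{-2s_j}$. So the smallest $\rho_v$ with $v\in\Sigma_j$ is $O(Y_j^{-2})$. If $s_j\ge2$, the product of the two smallest is $O(Y_j^{-4})$. Apply Lemma 7 to the factor or factors that give $Y_{(1)}$ and $Y_{(2)}$. ∎

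## 4. A saving when all heights are large

When every $Y_j$ equals $Y$, Proposition 8 gives the bound $T^\varepsilon Y^{-4}$. In this section we improve the exponent $4$.

**Proposition 9.** *Let $2\le B\le Q$. Let $\mathcal X$ be the set of $x=d/c\in K$, with $c,d\in\mathcal O$, $c\in K^\times$ and $|c|\le Q$, such that*
$$|x-\xi(\alpha_x)|\le Q^{-2}B^{-2s}\quad\text{for some }\alpha_x\in[0,1]^2.$$
*Then $\#\mathcal X\ll Q^{4+\varepsilon}B^{-1/(7s)}$.*

*Proof.* Fix a choice of $c$, $d$ and $\alpha_x$ for each $x$. By (3), distinct $x,x'\in\mathcal X$ satisfy $|x-x'|\ge Q^{-2}$. Hence
$$|\alpha_x-\alpha_{x'}|\ge Q^{-2}/(2A).\tag{7}$$
In particular $\#\mathcal X\ll Q^4$, so we may assume that $B$ is large. Put
$$T=Q/B,\qquad Z=B^{1/13},\qquad L=B^{1/7}Q^{-2},\qquad\sigma=T^2L=B^{-13/7}.$$
Divide $[0,1]^2$ into equal squares of side between $L/2$ and $L$. By (7), each contains $O(B^{2/7})$ of the points $\alpha_x$.

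**Step 1: removing bad squares.** Call a square *bad* if $\max_jy_j(\alpha,T)>Z$ at all of its points. By Proposition 8, the bad squares have total area $O(Q^\varepsilon Z^{-2})$. They therefore contain $O(Q^{4+\varepsilon}B^{-2/13})$ of the points $\alpha_x$, which is acceptable.

Fix a square that is not bad, and let $\mathcal X_0$ be the set of $x$ with $\alpha_x$ in this square. It suffices to prove
$$\#\mathcal X_0\ll B^{2/7-1/(7s)}.\tag{8}$$

Choose $\alpha_0$ in the square with $y_j(\alpha_0,T)\le Z$ for all $j$. The first minimum of $\Lambda_j(\alpha_0,T)$ is at least $1/Z$. By Minkowski's second theorem, its $(s_j+1)$-st minimum is $O(Z)$. Among any $s_j+1$ elements of $\mathcal O_j^2$ that are independent over $\mathbb Q$, two are independent over $K_j$. Combining the factors, we obtain $g_0,h_0,g_1,h_1\in\mathcal O$ with
$$g_0h_1-g_1h_0\in K^\times,\qquad|g_i|\ll ZT,\qquad|g_i\,\xi(\alpha_0)-h_i|\ll Z/T.\tag{9}$$

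**Step 2: a rank bound.** Call a complex polynomial in the variables $(x_v)_{v\in\Sigma}$ *multi-affine* if it has degree at most one in each variable. For each function $k:\Sigma\to\{0,1\}$, put
$$\Phi_k(x)=\prod_{v\in\Sigma}\big((h_{k(v)})_v-(g_{k(v)})_v\,x_v\big).$$
By the first condition in (9), these $2^s$ polynomials form a basis of the multi-affine polynomials. Let $m=s(s+1)/2$. We claim that
$$\operatorname{rank}\big(\Phi_k(x)\big)_{x\in\mathcal X_0,\,k}<m.\tag{10}$$

Multiply the row indexed by $x=d/c$ by the nonzero number $\prod_vc_v$. The resulting matrix $\mathsf E$ has entries
$$\mathsf E_{x,k}=\prod_{v\in\Sigma}\big(c\,h_{k(v)}-d\,g_{k(v)}\big)_v.$$
These are algebraic integers. The group $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ permutes $\Sigma$, and hence acts on $\mathsf E$ by permuting its columns. So every conjugate of an $m\times m$ minor of $\mathsf E$ is, up to sign, another such minor. If all these minors have absolute value less than $1$, then they all vanish.

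To bound the minors, put $\beta_x=T^2(\alpha_x-\alpha_0)$. Then $|\beta_x|\le\sigma$ and
$$T^2(x-\xi(\alpha_0))=\xi(\beta_x)+O(B^{-2s}).$$
We have the identity
$$\frac TZ(h_i-g_ix)=\frac{T(h_i-g_i\,\xi(\alpha_0))}Z-\frac{g_i}{ZT}\cdot T^2(x-\xi(\alpha_0)).$$
Using (9) and $B^{-2s}\le\sigma^s$, we deduce that
$$(T/Z)^s\,\Phi_k(x)=\Pi_k(\beta_x)+O(\sigma^s).$$
Here $\Pi_k$ is a polynomial in two variables, independent of $x$, of degree at most $s$ and with coefficients $O(1)$.

Take any $m\times m$ submatrix of $\big((T/Z)^s\Phi_k(x)\big)$, and let $0\le n\le s-1$. Discarding the monomials of degree at least $n$ from each $\Pi_k$, we see that the submatrix is within $O(\sigma^n)$ of a matrix of rank at most $n(n+1)/2$. So, in decreasing order, all of its singular values after the first $n(n+1)/2$ are $O(\sigma^n)$. Its determinant is therefore
$$\ll\prod_{n=0}^{s-1}\sigma^{n(n+1)}=\sigma^{2m(s-1)/3}.$$
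Since $|\prod_vc_v|\le Q^s$, each $m\times m$ minor of $\mathsf E$ is
$$\ll\big((BZ)^s\sigma^{2(s-1)/3}\big)^m=B^{m\left(\frac{14s}{13}-\frac{26(s-1)}{21}\right)}\le B^{-2m/39},$$
where we used $s\ge8$. For large $B$ the minors are thus less than $1$ in absolute value. This proves (10).

**Step 3: the points lie near a curve.** Let $0\le n\le s-1$, and choose $n+1$ of the linear forms $\xi_v$. Their products taken $n$ at a time form a basis of the complex binary forms of degree $n$, by Lagrange interpolation. So for each of the $m$ monomials $\mu$ of degree less than $s$ in two variables, there is a fixed multi-affine polynomial $\phi_\mu$ with $\phi_\mu(\xi(\gamma))=\mu(\gamma)$ for all $\gamma\in\mathbb R^2$.

The $m$ polynomials $\phi_\mu\big((x-\xi(\alpha_0))/L\big)$ are multi-affine in $x$. By (10), some linear combination of them vanishes on $\mathcal X_0$, with coefficients $b_\mu$ satisfying $\max|b_\mu|=1$. Put $\pi=\sum_\mu b_\mu\mu$, and let
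$$\gamma_x=(\alpha_x-\alpha_0)/L\in[-1,1]^2.$$
Since $(x-\xi(\alpha_0))/L=\xi(\gamma_x)+O(B^{-1/7})$, we have $\pi(\gamma_x)\ll B^{-1/7}$ for all $x\in\mathcal X_0$.

By (7), the points $\gamma_x$ are the centres of disjoint discs of radius $\asymp B^{-1/7}$. On these discs we still have $\pi\ll B^{-1/7}$. Now, for small $t>0$,
$$\operatorname{meas}\{\gamma\in[-2,2]^2:|\pi(\gamma)|\le t\}\ll t^{1/s}.$$
To see this, take polar coordinates about a point $\gamma^*\in[-2,2]^2$ with $|\pi(\gamma^*)|\gg1$. On each ray, $\pi=\pi(\gamma^*)\prod_i(1-r/r_i)$ with fewer than $s$ factors. If $|\pi|\le t$, one factor is $O(t^{1/s})$. This confines the bounded variable $r$ to a set of measure $O(t^{1/s})$.

Comparing areas gives $\#\mathcal X_0\cdot B^{-2/7}\ll B^{-1/(7s)}$, which is (8). ∎

**Proposition 10.** *Put $\kappa=1/(30s^3)$. For $1\le Y\le P^{1/2}$,*
$$\operatorname{meas}\{\alpha\in[0,1]^2:y_j(\alpha,P)\ge Y\text{ for all }j\}\ll P^\varepsilon Y^{-4-\kappa}.$$

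*Proof.* We may assume that $Y$ is large. It suffices to bound the measure of one nonempty cell $E$, with $T=P$ and every $Y_j=Y$. Put $Q=P/Y$ and $\nu=1/(30s^2)$.

Suppose first that some $C_v\le QY^{-\nu}$. Lemma 7 gives $\prod_{v\in\Sigma}\rho_v\ll Y^{-2s-\nu}$. Taking the two smallest $\rho_v$, we get $\operatorname{meas}E\ll Y^{-4-2\nu/s}=Y^{-4-2\kappa}$.

Otherwise, (5) shows that for each $\alpha\in E$ there is $x=d/c$, with $c\in K^\times$ and $|c|\le Q$, such that
$$|\xi(\alpha)-x|\le2Y^\nu P^{-2}\le Q^{-2}Y^{-1}.$$
Each $x$ accounts for a set of $\alpha$ of measure $O(Y^{2\nu}P^{-4})$. Proposition 9, with $B=Y^{1/(2s)}\le Q$, gives
$$\operatorname{meas}E\ll Q^{4+\varepsilon}Y^{-1/(14s^2)}\cdot Y^{2\nu}P^{-4}\ll P^\varepsilon Y^{-4-1/(210s^2)}.$$
This suffices, since $210s^2\le30s^3$. ∎

## 5. Moments on the minor arcs

Put
$$\kappa'=\frac{\kappa}{8+2\kappa}=\frac1{240s^3+2}.$$

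**Proposition 11.** *If $s\ge9$, then*
$$\int_{\mathfrak m}|S(\alpha)|\,d\alpha\ll P^{s-4-(s-8)/3-\kappa'/3+\varepsilon}.$$
*If $s=8$ and $0\le\tau\le\kappa'/4$, then*
$$\int_{\mathfrak m}|P^{-4}S(\alpha)|^{1+\tau}\,d\alpha\ll P^\varepsilon.$$

*Proof.* Divide $\mathfrak m$ into $O((\log P)^s)$ sets $\mathcal E$ on which $Y_j\le y_j(\alpha,P)<2Y_j$, where each $Y_j\ge1$ is a power of two. Fix a nonempty $\mathcal E$, and put $X=(Y_{(1)}Y_{(2)})^{1/2}$.

By Lemma 6, $Y_{(s)}\le P^{1/2}$. So Propositions 8 and 10 give
$$\operatorname{meas}\mathcal E\ll P^\varepsilon\min\big(X^{-4},\,Y_{(s)}^{-4-\kappa}\big).$$
Take a weighted geometric mean, with weight $1/(8+2\kappa)$ on the second bound. This yields
$$\operatorname{meas}\mathcal E\ll P^\varepsilon X^{-7/2-\kappa'}\,Y_{(s)}^{-1/2}.$$

In Lemma 5, use $Y_{(i)}\le X$ for $3\le i\le7$, and $Y_{(i)}\le Y_{(8)}$ for $8\le i<s$. On $\mathcal E$ we obtain
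$$S(\alpha)\ll P^{s/2}X^{7/2}\,Y_{(8)}^{(s-8)/2}\,Y_{(s)}^{1/2}.$$
Therefore
$$\int_{\mathcal E}|S(\alpha)|\,d\alpha\ll P^{s/2+\varepsilon}X^{-\kappa'}\,Y_{(8)}^{(s-8)/2}.\tag{11}$$

If $s\ge9$, use $X\ge Y_{(8)}$ and then $Y_{(8)}\ll P^{1/3}$. Since $\frac s2+\frac{s-8}6=s-4-\frac{s-8}3$, this gives the first claim.

If $s=8$, then $P^{-4}S\ll X^4$ on $\mathcal E$, so $|P^{-4}S|^\tau\ll X^{\kappa'}$. The second claim now follows from (11). ∎

Since $\kappa'/3>10^{-5}s^{-3}$, Lemma 4 and Proposition 11 prove Theorem 1 for $s\ge9$.

## 6. Eight variables

Now let $s=8$. Put
$$r=500000,\qquad r'=\frac r{r-1},\qquad\eta=\frac1{108r}.$$
Since $r'-1<1/491528=\kappa'/4$, Proposition 11 gives
$$\|S\|_{L^{r'}(\mathfrak m)}\ll P^{4+\varepsilon}.\tag{12}$$
In this section we use the parameters
$$Q=P^{4/3+1/54},\quad Q_1=P^{1/6},\quad Q_2=\frac Q{Q_1},\quad V=\frac QP=P^{19/54},\quad H=\frac{P^{2-\eta}}Q.$$
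Note that $Q^3=P^{4+1/18}$.

### 6.1 An approximate partition of unity

Let $\mathcal Q$ be the set of products $q=p_1p_2$ of primes $p_i\in(Q_i,2Q_i]$. Then $Q<q\le4Q$. Define subsets $\mathcal F_0\supset\mathcal F_1\supset\mathcal F_2$ of $(\mathbb Q/\mathbb Z)^2$ as follows.

* $\mathcal F_0$ consists of all $a/q$ with $q\in\mathcal Q$ and $\gcd(a,q)=1$.
* $\mathcal F_1$ consists of those for which also $\gcd(f(a),q)=1$.
* $\mathcal F_2$ consists of those in $\mathcal F_1$ for which the lattice $\Gamma(a,q)=\mathbb Za+q\mathbb Z^2$ has no vector $k$ with $0<|k|\le H$.

The lattice $\Gamma(a,q)$ has covolume $q$. All three sets are stable under multiplying $a$ by a unit modulo $q$.

Put $\mathcal N=\#\mathcal F_0\asymp Q^3/(\log P)^2$. Fix a smooth function $\phi\ge0$ supported in $[-1,1]^2$, with $\int\phi=1$. Define
$$\Omega(\alpha)=\frac{P^4}{\mathcal N}\sum_{a/q\in\mathcal F_2}\ \sum_{n\in\mathbb Z^2}\phi\big(P^2(\alpha+n-a/q)\big).$$

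**Lemma 12.** *On $(\mathbb R/\mathbb Z)^2$, the following hold:*

1. *$\Omega$ vanishes on $\mathfrak M$;*
2. *$\|\Omega\|_\infty\ll P^{\eta+\varepsilon}$;*
3. *$\|\Omega-1\|_1\ll P^{-1/36+\varepsilon}$.*

*Proof.* (1) Suppose that a point of the major arc about $a'/q'$ lies within $P^{-2}$ of some $a/q\in\mathcal F_0$. These fractions are distinct, since $q>W\ge q'$. Hence
$$\frac1{qq'}\le\Big|\frac aq-\frac{a'}{q'}\Big|\le\frac W{q'P^2}.$$
This contradicts $4QW<P^2$.

(2) Fix $\alpha$, and suppose that $a/q\in\mathcal F_2$ lies within $P^{-2}$ of it. If $a'/q'\in\mathcal F_0$ does too, then, for suitable representatives,
$$k=q'a-qa'\in\Gamma(a,q),\qquad|k|\le32Q^2/P^2.$$
The vector $k$ determines $q'$ modulo $q$, so it arises from $O(1)$ fractions $a'/q'$. The first minimum of $\Gamma(a,q)$ exceeds $H$. So the number of possible $k$ is
$$\ll1+\frac{Q^2}{P^2H}+\frac{Q^4}{P^4q}\ll P^{\eta-4}Q^3.$$
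This proves the second assertion.

(3) Define $\Omega_0$ in the same way as $\Omega$, but with $\mathcal F_0$ in place of $\mathcal F_2$. It has mean $1$. Its Fourier coefficient at $n\ne0$ is
$$\frac{\widehat\phi(n/P^2)}{\mathcal N}\sum_{q\in\mathcal Q}\prod_{p\mid q}(p^2\mathbf 1_{p\mid n}-1).$$
The sum over $q$ has absolute value at most
$$\sum_{q\le4Q}\gcd(q,n)^2\le4Q\sum_{d\mid n,\ d\le4Q}d.$$
By Parseval's identity, Cauchy's inequality and the divisor bound,
$$\|\Omega_0-1\|_2^2\ll\frac{Q^2}{\mathcal N^2}\sum_{d\le4Q}d^2\sum_{\substack{n\ne0\\ d\mid n}}|n|^\varepsilon|\widehat\phi(n/P^2)|^2\ll\frac{P^{4+\varepsilon}}{Q^3}=P^{-1/18+\varepsilon}.$$

The form $f$ has $O(p)$ zeros modulo a large prime $p$. So $\#(\mathcal F_0\setminus\mathcal F_1)\ll Q^3/Q_1$.

If $k\in\Gamma(a,q)$, then $k_1a_2\equiv k_2a_1\pmod q$. For given $k$ and $q$, this congruence has $q\gcd(k,q)$ solutions $a$. Hence
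$$\#(\mathcal F_1\setminus\mathcal F_2)\le\sum_{q\in\mathcal Q}q\sum_{0<|k|\le H}\gcd(k,q)\ll Q^2H^2\le P^4.$$
It follows that $\|\Omega_0-\Omega\|_1=\#(\mathcal F_0\setminus\mathcal F_2)/\mathcal N\ll P^{-1/18+\varepsilon}$. This completes the proof. ∎

### 6.2 Complete sums

Put
$$G(a,u)=u^T\operatorname{adj}(M_a)\,u.$$
This polynomial is bihomogeneous, of degree $7$ in $a$ and degree $2$ in $u$. For $u\in\mathbb Z^8$, let $z(u)$ be the number of primitive $k\in\mathbb Z^2$ with $G(k,u)=0$.

**Lemma 13.** *Over $\mathbb Q$, and over $\mathbb F_p$ for all large $p$, the binary form $G(\cdot,u)$ is nonzero whenever $u\ne0$. Moreover,*
$$\sum_{0<|u|\le U}z(u)\ll U^{15/2}\log U\qquad(U\ge2).$$

*Proof.* Over the algebraic closure, $M_1^{-1}M_2$ has eight distinct eigenvalues $\mu_i$, and its eigenvectors $x_i$ form a basis. For $a=(-\mu_i,1)$, the symmetric matrix $M_a$ has kernel spanned by $x_i$. Its adjugate is therefore a nonzero multiple of $x_ix_i^T$. If $G(\cdot,u)=0$, then $u\cdot x_i=0$ for every $i$, and so $u=0$. This proves the first claim. It also shows that $z(u)\le14$ for $u\ne0$.

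Next, $G$ is irreducible over $\mathbb C$. Indeed, any factors are bihomogeneous. Two factors linear in $u$ are impossible, because $G((1,0),u)$ has rank $8$. A nonconstant factor depending only on $a$ would make $\operatorname{adj}M_a$ vanish at some $a\ne0$, contrary to Lemma 3.

So $G((t,1),u)$ is irreducible and has degree $7$ in $t$. By (C), it has a rational root for $O(U^{15/2}\log U)$ vectors $u$ with $|u|\le U$. Finally, $G((1,0),u)=0$ for $O(U^7)$ such vectors. ∎

Let $q$ be odd and squarefree, with $\gcd(f(a),q)=1$. Complete the square in $S_q(a,u)$, and diagonalize modulo each prime $p\mid q$. The eighth power of the quadratic Gauss sum modulo $p$ is $p^4$. So
$$S_q(a,u)=q^4\Big(\frac{f(a)}q\Big)\,e\Big(-\frac{\overline{2f(a)}\,G(a,u)}q\Big),$$
where the bar denotes an inverse modulo $q$. Replacing $a$ by $ta$, with $t$ a unit, preserves the Jacobi symbol and multiplies the numerator in the exponential by $\bar t$. Hence
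$$\sum_{t\in(\mathbb Z/q\mathbb Z)^\times}S_q(ta,u)=q^4\Big(\frac{f(a)}q\Big)\,c_q(G(a,u)).\tag{13}$$
Here $c_q(n)=\prod_{p\mid q}(p\mathbf 1_{p\mid n}-1)$ is the Ramanujan sum, and $|c_q(n)|\le\gcd(q,n)$.

For large primes $p$, put
$$b_p(u)=p^{-5}\sum_{\substack{a\bmod p\\ p\nmid f(a)}}S_p(a,u)=\frac1p\sum_{[a]\in\mathbb P^1(\mathbb F_p)}\Big(\frac{f(a)}p\Big)c_p(G(a,u)).$$
We always have $|b_p(u)|\le p$. By Lemma 13, $|b_p(u)|\le8$ if $p\nmid u$. Also $\sum_{u\bmod p}S_p(a,u)=p^8$ for every $a$. Therefore
$$p^{-8}\sum_{u\bmod p}b_p(u)\ll p^{-3},\qquad p^{-8}\sum_{u\bmod p}b_p(u)^2\ll1.\tag{14}$$

### 6.3 Cancellation

**Lemma 14.** *We have $\displaystyle\int_{[0,1]^2}S(\alpha)\,\Omega(\alpha)\,d\alpha\ll P^{4-2\eta+\varepsilon}$.*

*Proof.* The integral equals $\mathcal N^{-1}\int\phi(\gamma)(\mathcal T_1-\mathcal T_2)\,d\gamma$, where
$$\mathcal T_1=\sum_{a/q\in\mathcal F_1}S\Big(\frac aq+\frac\gamma{P^2}\Big),\qquad\mathcal T_2=\sum_{a/q\in\mathcal F_1\setminus\mathcal F_2}S\Big(\frac aq+\frac\gamma{P^2}\Big).$$
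It suffices to show that $Q^{-3}\mathcal T_i\ll P^{4-2\eta+\varepsilon}$, uniformly for $|\gamma|\le1$.

For such $\gamma$, the functions $I(\gamma,\cdot)$ form a bounded set of Schwartz functions. So in (2), the terms with $|u|>U:=VP^\varepsilon$ are negligible.

**The sum $\mathcal T_1$.** Put $\psi_q(z)=(Q/q)^3I(\gamma,Qz/q)$. These functions also form a bounded set of Schwartz functions. By (2), (13) and the Chinese remainder theorem,
$$\mathcal T_1=P^8Q^{-3}\sum_{p_2}\sum_{u\in\mathbb Z^8}b_{p_2}(u)\sum_{p_1}b_{p_1}(u)\,\psi_{p_1p_2}(u/V).$$
The term $u=0$ contributes $O(P^8/Q)$. If $0<|u|\le U$, then $p_2\nmid u$, so $b_{p_2}(u)\ll1$. Cauchy's inequality now gives
$$\mathcal T_1\ll\frac{P^8}Q+P^8Q^{-3}U^4\sum_{p_2}\bigg(\sum_{u\in\mathbb Z^8}\Big|\sum_{p_1}b_{p_1}(u)\,\psi_{p_1p_2}(u/V)\Big|^2\bigg)^{1/2}.$$

Expand the square. The function $b_{p_1}b_{p_1'}$ has period $p_1p_1'\le4Q_1^2=4VP^{-1/54}$. By Poisson summation, we may replace it by its mean value, with negligible error.

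By (14), this mean is $O(1)$ if $p_1=p_1'$, and $O(Q_1^{-6})$ otherwise. So the sum over $u$ is $O(V^8Q_1)$. Since $PV=Q$, we conclude that
$$Q^{-3}\mathcal T_1\ll P^8Q^{-4}+P^\varepsilon Q^3Q_1^{-1/2}\ll P^{4-1/36+\varepsilon}.$$

**The sum $\mathcal T_2$.** Call a class $[a]\in\mathbb P^1(\mathbb Z/q\mathbb Z)$ *short* if $\Gamma(a,q)$ contains a vector $k$ with $0<|k|\le H$. By (2) and (13),
$$\mathcal T_2\ll1+P^8Q^{-4}\sum_{|u|\le U}\mathcal R(u),\qquad\mathcal R(u)=\sum_{q\in\mathcal Q}\ \sum_{[a]\text{ short}}\gcd(q,G(a,u)).$$
Trivially $\mathcal R(0)\ll Q^3$. Now let $0<|u|\le U$.

For a short class, we have $k\equiv ta\pmod q$ for some integer $t$. Here $p_2\nmid t$, since $0<|k|\le H<Q_2$. Let $k_0=k/\gcd(k_1,k_2)$. There are two cases.

* If $p_1\nmid t$, then $[a]=[k_0]$ modulo $q$, and $|k_0|\le H$.
* If $p_1\mid t$, then $p_1\mid k$. So $|k_0|\le H/Q_1$, and $[a]=[k_0]$ modulo $p_2$.

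For $n\ne0$ we have $\sum_{q\le X}\gcd(q,n)\ll X|n|^\varepsilon$, while for $n=0$ this sum is at most $X^2$. So the classes of the first kind contribute to $\mathcal R(u)$ at most
$$\sum_{\substack{|k_0|\le H\\ k_0\text{ primitive}}}\ \sum_{q\le4Q}\gcd(q,G(k_0,u))\ll P^\varepsilon H^2Q+z(u)Q^2.$$

For the second kind, note that only $O(1)$ of the primes $p_1$ divide $u$. So Lemma 13 gives
$$\sum_{p_1}\ \sum_{[a]\in\mathbb P^1(\mathbb F_{p_1})}\gcd(p_1,G(a,u))\ll Q_1^2.$$
These classes therefore contribute
$$\ll Q_1^2\big(P^\varepsilon(H/Q_1)^2Q_2+z(u)Q_2^2\big)\ll P^\varepsilon H^2Q+z(u)Q^2.$$

Summing over $u$ with Lemma 13, we obtain
$$Q^{-3}\mathcal T_2\ll P^\varepsilon\big(P^8Q^{-4}+Q^2H^2+Q^3V^{-1/2}\big)\ll P^\varepsilon\big(P^{8/3}+P^{4-2\eta}+P^{4-13/108}\big).$$
This proves the lemma. ∎

### 6.4 Proof of Theorem 1 for $s=8$

Since $\Omega$ vanishes on $\mathfrak M$,
$$\int_{\mathfrak m}S=\int_{[0,1]^2}S\,\Omega+\int_{\mathfrak m}S\,(1-\Omega).$$
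The first integral on the right is $O(P^{4-2\eta+\varepsilon})$, by Lemma 14. By Lemma 12,
$$\|1-\Omega\|_r\le\|1-\Omega\|_\infty^{1-1/r}\,\|1-\Omega\|_1^{1/r}\ll P^{\eta-1/(36r)+\varepsilon}=P^{-2\eta+\varepsilon}.$$
By Hölder's inequality and (12), the second integral is also $O(P^{4-2\eta+\varepsilon})$. Together with Lemma 4, this gives
$$N_w(P)=\mathfrak S\,\mathfrak J(w)P^4+O(P^{4-2\eta+\varepsilon}).$$
Finally, $2\eta=1/(2.7\cdot10^7)>10^{-5}\cdot8^{-3}$. This completes the proof of Theorem 1. ∎

## 7. Proof of Corollary 2

The functional $w\mapsto\mathfrak S\,\mathfrak J(w)=\lim_{P\to\infty}P^{4-s}N_w(P)$ is positive, so it is given by a Radon measure $\mu$. By scaling, $\mu(tE)=t^{s-4}\mu(E)$ for $t>0$. Let $\mathcal B=[-1,1]^s$, so that $c_F=\mu(\mathcal B)$.

Consider the Fréchet space of smooth functions supported in $2\mathcal B$. By Theorem 1, the continuous linear functionals
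$$w\mapsto P^{\Delta}\Big(P^{4-s}N_w(P)-\int w\,d\mu\Big)\qquad(P\ge1)$$
are pointwise bounded on this space. By the Banach–Steinhaus theorem, they are uniformly $O(\|w\|_{C^k})$ for some fixed $k$, with an implied constant independent of $w$.

For $0<t<1/2$, choose smooth functions $w_\pm$ with $\|w_\pm\|_{C^k}\ll t^{-k}$ and
$$\mathbf 1_{(1-t)\mathcal B}\le w_-\le\mathbf 1_{\mathcal B}\le w_+\le\mathbf 1_{(1+t)\mathcal B}.$$
The number of integral zeros in $P\mathcal B$ is then $P^{s-4}\big(c_F+O(t+t^{-k}P^{-\Delta})\big)$. Taking $t=P^{-\Delta/(k+1)}$ proves the corollary. ∎
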